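\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Quasi-periodic steady gravity waves]{On spatially quasi-periodic steady gravity waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two-dimensional steady irrotational water waves under the action of gravity alone. Baesens and MacKay predicted in 1992 that some of these waves have quasi-periodic profiles, and such waves have since been computed. We prove that they exist. On deep water, for every Diophantine ratio of wave numbers outside a discrete set, an analytic curve of quasi-periodic waves bifurcates from the branch of Stokes waves. Such curves exist for all sufficiently large finite depths as well. The proof combines the growth of the Morse index along the global branch with a bifurcation theorem involving small divisors, which requires neither a centre manifold nor a twist condition.
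\end{abstract}

\maketitle

\section{Introduction}

We study waves of permanent form on an inviscid fluid in two dimensions. The flow is irrotational and there is no surface tension. The classical solutions of this problem are periodic or solitary. Our question is whether the profile of a steady wave can be quasi-periodic, with two rationally independent wave numbers.

When surface tension is present, two linear waves of different lengths can travel at the same speed, and small quasi-periodic waves can be sought near their superposition. This was done for a normal form by Bridges and Dias \cite{BD}, numerically by Wilkening and Zhao \cite{WZ1}, and rigorously, for the wave numbers $1$ and $\sqrt2$, by He, Xiao and Cao \cite{HXC}. For pure gravity waves the speed determines the wave number, so this route is closed. Starting from the subharmonic bifurcations computed by Chen and Saffman \cite{CS}, Baesens and MacKay \cite{BM} predicted quasi-periodic waves near steep Stokes waves on deep water. Their argument assumes a centre manifold and a non-degeneracy condition. The bifurcations were later found numerically by Wilkening and Zhao \cite{WZ2,WZ3} and by Dyachenko and Semenova \cite{DS}.

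To our knowledge, no existence proof has been given. The subharmonic waves of Buffoni, Dancer and Toland \cite{BDT2} and of Kozlov \cite{K2} are periodic, and so are the asymmetric waves of Wang, Yan and Zhou \cite{WYZ}. The waves obtained by KAM theory in \cite{BBHM,FG} are quasi-periodic in time, periodic in space and not steady. In this paper we prove that quasi-periodic steady gravity waves exist.

Our starting point is the idea by which Kozlov \cite{K1} proved non-uniqueness of rotational solitary waves, and which goes back to Plotnikov \cite{P} and to \cite{BDT2}. The Morse index is unbounded along an analytic branch that approaches the extreme wave. Hence the branch has a first degenerate point, and up to that point the index is low enough to control the spectrum. We apply this idea to perturbations with a real Floquet exponent.

\subsection{Statement of the main result}

In the frame of the wave the fluid occupies the domain $\{-h<Y<\eta(X)\}$, where $0<h\le\infty$. In suitable units the stream function satisfies
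\begin{equation}\label{ww}
\begin{aligned}
&\Delta\Psi=0&&\text{for }-h<Y<\eta(X),\\
&\Psi=0,\quad |\nabla\Psi|^2+2\lambda Y=1&&\text{for }Y=\eta(X),\\
&\Psi=\text{const}&&\text{for }Y=-h,\text{ if }h<\infty,\\
&\nabla\Psi\to(0,1)&&\text{as }Y\to-\infty,\text{ if }h=\infty .
\end{aligned}
\end{equation}
Here $\lambda>0$ is the dimensionless gravity. We put $\T=\R/2\pi\Z$. A number $\omega$ is \emph{Diophantine} if there are $\gamma>0$ and $\nu\ge1$ such that
\begin{equation}\label{dioph}
|k_1+\omega k_2|\ge\gamma|k_2|^{-\nu}\qquad\text{for all }k_1,k_2\in\Z,\ k_2\neq0 .
\end{equation}
Almost every real number has this property.

\begin{theorem}\label{Tmain}
There is a set $\mathcal E\subset(0,1/2)$ without accumulation points in $(0,1/2)$ such that the following holds. Let $\omega\in(0,1/2)\setminus\mathcal E$ be Diophantine. Let $h=\infty$, or let $h$ be finite and larger than a constant depending on $\omega$. Then \eqref{ww} has a family of solutions $(\Psi_\eps,\eta_\eps,\lambda_\eps)$, $|\eps|<\eps_0$, with $\partial_Y\Psi_\eps>0$ and
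\[
\eta_\eps(X)=N_\eps(\alpha_\eps X,\omega\alpha_\eps X).
\]
The functions $\lambda_\eps>0$, $\alpha_\eps>0$ and $N_\eps(\varphi)$ are real-analytic in $(\eps,\varphi)\in(-\eps_0,\eps_0)\times\T^2$. The profile $\eta_0$ is periodic, and $\eta_\eps$ is not periodic for $\eps\ne0$. If $h=\infty$, then $\alpha_\eps=1$ and $\eta_0$ is a Stokes wave from the principal branch.
\end{theorem}

Changing the basis of the torus removes the exceptional set from the existence statement.

\begin{corollary}\label{Cmain}
Let $k_1,k_2>0$ have a Diophantine ratio. For any value of gravity there is a steady wave on deep water whose profile is not periodic and has the form $N(k_1X,k_2X)$, with $N$ real-analytic on $\T^2$.
\end{corollary}

Both assertions are proved in Sect.~\ref{Sfinal}.

\subsection{Main steps of the proof. The branch of Stokes waves and its Floquet exponents}

We use Babenko's equation \cite{Ba}
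\begin{equation}\label{bab}
\mathcal B(\lambda,w):=Kw-\lambda\Big(w+wKw+\tfrac12K(w^2)\Big)=0 .
\end{equation}
Here $K=K(D)$ and $D=-i\,d/d\xi$, with $K(t)=t\coth(ht)$ if $h<\infty$ and $K(t)=|t|$ if $h=\infty$. The symbol $K$ is even and has Lipschitz constant $1$. If $w(\xi)=W(\xi,\omega\xi)$, then \eqref{bab} becomes an equation for $W$ on $\T^2$, with
\[
D=D_1+\omega D_2,\qquad D_j=-i\,\partial/\partial\varphi_j .
\]
By a \emph{regular wave} we mean a non-constant, even, real-analytic, $2\pi$-periodic solution of \eqref{bab} such that
\begin{equation}\label{reg}
\lambda>0,\qquad a:=1-2\lambda w>0,\qquad 1+Kw>0 .
\end{equation}

Let $L=\partial_w\mathcal B(\lambda,w)$. Its action on Bloch functions is $L(e^{i\tau\xi}v)=e^{i\tau\xi}L_\tau v$, where
\begin{equation}\label{Ltau}
L_\tau=\tfrac12\big(aK(D+\tau)+K(D+\tau)a\big)-\lambda(1+Kw).
\end{equation}
The operator $L_\tau$ differs from $a^{1/2}|D|a^{1/2}$ by a bounded one. So it is self-adjoint in $L^2(\T)$ with domain $H^1(\T)$, is bounded below, and has discrete spectrum. We write $\ind$ for the number of negative eigenvalues. The operators $L_\tau$, $L_{-\tau}$ and $L_{\tau+1}$ are unitarily equivalent, and $L_0w'=0$.

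The following result is proved in \cite{BDT1,BDT2}; see also \cite[Chapters 10 and 11]{BT}. Part (iii) rests on Plotnikov's method \cite{P} and reflects the approach to the extreme wave.

\begin{theorem}\label{Tbranch}
Let $h=\infty$. There is a continuous curve $(\lambda_s,w_s)\in\R\times H^1(\T)$, $s\ge0$, which starts at $(1,0)$ and consists of regular waves for $s>0$. Moreover:

{\rm(i)} near every $s>0$ the curve has a real-analytic reparametrization;

{\rm(ii)} in each bounded interval there are only finitely many $s$ for which $\ker L_0$ contains a non-zero even function;

{\rm(iii)} $\ind L_0$ is unbounded along the curve.
\end{theorem}

This curve is the principal branch of Stokes waves. Given $\omega\in(0,1/2)$, we look for a regular wave $(\lambda_*,w_*)$ with the following three properties.

\smallskip
(A) The kernel of $L_0$ is spanned by $w_*'$. Consequently the nearby even periodic solutions form an analytic curve $w(\lambda)$.

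(B) The operator $L_\tau$ is invertible for $\tau\in(0,1/2]\setminus\{\omega\}$, and $\|L_\tau^{-1}\|\le C\tau^{-2}$ for small $\tau>0$.

(C) Zero is a simple eigenvalue of $L_\omega$. Its continuation $\mu(\tau,\lambda)$, as an eigenvalue of $L_\tau$ at the wave $w(\lambda)$, satisfies $\mu_\tau\ne0$ and $\mu_\lambda\neq0$ at $(\omega,\lambda_*)$.

\begin{theorem}\label{Tspec}
There is a set $\mathcal E\subset(0,1/2)$ without accumulation points in $(0,1/2)$ such that for every $\omega\in(0,1/2)\setminus\mathcal E$ some wave on the principal branch satisfies {\rm(A)--(C)}. For such $\omega$, a regular wave satisfying {\rm(A)--(C)} exists also for every sufficiently large finite $h$.
\end{theorem}

\begin{theorem}\label{Tbif}
Let $0<h\le\infty$, let $\omega\in(0,1/2)$ be Diophantine, and let a regular wave $(\lambda_*,w_*)$ satisfy {\rm(A)--(C)}. Let $v$ be a unit vector in $\ker L_\omega$ with real Fourier coefficients. Then \eqref{bab} has real, even solutions $(\lambda_\eps,W_\eps)$ on $\T^2$, real-analytic in $(\eps,\varphi)$ for small $\eps$, such that
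\begin{equation}\label{expansion}
\lambda_\eps=\lambda_*+O(\eps),\qquad
W_\eps=w(\lambda_\eps)(\varphi_1)+\eps\sqrt2\,\re\big(v(\varphi_1)e^{i\varphi_2}\big)+O(\eps^2).
\end{equation}
\end{theorem}

Theorem \ref{Tbif} resembles the Crandall--Rabinowitz theorem. However, the linearization on $\T^2$ is not a Fredholm operator, because the numbers $n\omega$ come arbitrarily close to $0$ and $\pm\omega$ modulo $1$. We use Newton's method with approximate inverses, as in Zehnder \cite{Ze}. The inverses are built from the derivatives of the approximate solution with respect to the two phases. This device comes from KAM theory in configuration space, due to Moser and to Salamon and Zehnder \cite{SZ}, and extended to non-local interactions by de la Llave \cite{Ll}.

\begin{remark}
Theorem \ref{Tbif} holds at every depth, but we verify its hypotheses only for large and infinite depth. We do not know whether $\mathcal E$ is empty.
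\end{remark}

\subsection{Conformal transform}

The passage from \eqref{bab} to \eqref{ww} is standard for periodic waves. We need its quasi-periodic version.

\begin{lemma}\label{Lconf}
Let $\omega$ be Diophantine, and let $W$ be a real-analytic solution of \eqref{bab} on $\T^2$ satisfying \eqref{reg}. Then \eqref{ww} has a solution with $\Psi_Y>0$ and $\eta(X)=N(\alpha X,\omega\alpha X)$, where $N$ is real-analytic on $\T^2$, and $\alpha=1$ if $h=\infty$. If $\eta$ is periodic, then so is $W(\xi,\omega\xi)$.
\end{lemma}

\begin{proof}
For a real-analytic $F$ on $\T^2$, let $\widetilde F(\xi,\psi)$ be the bounded harmonic function in $-h<\psi<0$ that equals $F(\xi,\omega\xi)$ for $\psi=0$ and vanishes on the bottom if $h<\infty$. Then $Z_F=1+\widetilde F_\psi+i\widetilde F_\xi$ is a bounded holomorphic function of $\zeta=\xi+i\psi$. It is real on the bottom, or tends to $1$ at infinite depth, and $\re Z_F=1+KF$ for $\psi=0$.

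By \eqref{reg} and the maximum principle, $\re Z_W\ge c>0$. Let $z$ be a primitive of $Z_W$ with $\im z=\psi+\widetilde W$. Then $|z(\zeta_1)-z(\zeta_2)|\ge c|\zeta_1-\zeta_2|$, and $z=X+iY$ maps conformally onto a domain $\{-h<Y<\eta(X)\}$.

With $F=\lambda W^2-W$, equation \eqref{bab} states that $(1-2\lambda W)\overline{Z_W}=Z_F$ for $\psi=0$. Thus $Z_WZ_F$ is real on the boundary. It is therefore a constant $b>0$, and $b=1$ if $h=\infty$. Hence $(1-2\lambda W)|Z_W|^2=b$ on the surface, and $\Psi=\sqrt b\,\psi$ solves \eqref{ww}. Also $\Psi_Y=\sqrt b\,\re(1/Z_W)>0$.

Let $1/\alpha$ be the mean of $1+KW$. By \eqref{dioph} there is an analytic $G$ on $\T^2$ such that $X=\xi/\alpha+G(\xi,\omega\xi)$ on the surface. The map $\Theta(\varphi)=\varphi+\alpha G(\varphi)(1,\omega)$ has Jacobian $\alpha(1+KW)>0$ and degree one, so it is a diffeomorphism of $\T^2$. We take $N=W\circ\Theta^{-1}$.

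If $\eta$ has a period $p$, then $\zeta\mapsto z^{-1}(z(\zeta)+p)$ is a conformal automorphism of the strip or half-plane with bounded, non-zero displacement. It is therefore a real translation, and $W(\xi,\omega\xi)$ is periodic.
\end{proof}

\section{Some spectral properties of Stokes waves}\label{Sspec}

In this section $h=\infty$ and $(\lambda,w)=(\lambda_s,w_s)$. We denote the normalized inner product of $L^2(\T)$ by $(\cdot,\cdot)$. The eigenvalues of $L_\tau$, in increasing order, are continuous in $(\tau,s)$.

\subsection{A linear pencil}

Let $P_+$ and $P_-$ be the orthogonal projections onto the modes $e^{ij\xi}$ with $j\ge0$ and $j\le-1$, respectively. Put
\[
J=P_+aP_+-P_-aP_-,\qquad M_\tau=L_0+\tau J\quad(\tau\in\R).
\]
Since $a>0$, the bounded self-adjoint operator $J$ is invertible.

\begin{lemma}\label{Lpencil}
For $0\le\tau\le1$ we have
\begin{equation}\label{pencil}
M_\tau=L_\tau,\qquad \ind M_{-\tau}\le\ind M_\tau+1 .
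\end{equation}
In particular, $\ind L_0\le2\ind L_{1/2}+1$.
\end{lemma}

\begin{proof}
For these $\tau$ we have $|D+\tau|=|D|+\tau(P_+-P_-)$. Since $a(P_+-P_-)+(P_+-P_-)a=2J$, the first relation follows from \eqref{Ltau}.

The equality $|D-\tau|=|D|-\tau(P_+-P_-)$ holds on every mode except the constant one. So the quadratic forms of $M_{-\tau}$ and $L_{-\tau}$ agree on functions of mean zero. This gives $\ind M_{-\tau}\le\ind L_{-\tau}+1=\ind L_\tau+1$. The last assertion follows from $2L_0=M_{1/2}+M_{-1/2}$.
\end{proof}

We introduce the indefinite form and the operator
\[
[u,v]=(Ju,v),\qquad H=-J^{-1}L_0 .
\]
Then $H$ is self-adjoint with respect to $[\cdot,\cdot]$, and
\begin{equation}\label{MH}
M_\tau=J(\tau-H),\qquad (M_\tau u,v)=[(\tau-H)u,v].
\end{equation}
Thus, for $0\le\tau\le1$, the kernel of $L_\tau$ is the eigenspace of $H$ for the eigenvalue $\tau$. Eigenvectors for different real eigenvalues are $[\cdot,\cdot]$-orthogonal.

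Note that $[u,u]$ is the mean of $a(|P_+u|^2-|P_-u|^2)$. For $s>0$ the functions $v_0=w'$ and $v_1=e^{-i\xi}w'$ are eigenvectors of $H$ with the eigenvalues $0$ and $1$. Since $w'$ is real and has mean zero, $|P_+v_j|=|P_-v_j|$, and therefore
\begin{equation}\label{neutral}
[v_0,v_0]=[v_1,v_1]=0 .
\end{equation}

\subsection{Real Floquet exponents before the first antiperiodic degeneracy}

At $s=0$ we have $L_\tau=|D+\tau|-1$. For $0<\tau<1$ this operator is invertible and has two negative eigenvalues. If $L_{1/2}$ were invertible for all $s$, Lemma \ref{Lpencil} would give $\ind L_0\le5$ along the whole branch, contrary to Theorem \ref{Tbranch}(iii). So there is a first point $s_1>0$ at which $\ker L_{1/2}\ne\{0\}$, and
\begin{equation}\label{low}
L_{1/2}\text{ is invertible and }\ind L_{1/2}=2\quad\text{for }0\le s<s_1 .
\end{equation}

\begin{proposition}\label{Pcross}
At $s=s_1$ we have $\ind L_\omega\ge3$ for every $\omega\in(0,1/2)$.
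\end{proposition}

\begin{proof}
Since $L$ is real, we can choose $v_{1/2}\in\ker L_{1/2}\setminus\{0\}$ with $e^{i\xi/2}v_{1/2}$ real. Then $|P_+v_{1/2}|=|P_-v_{1/2}|$, so $[v_{1/2},v_{1/2}]=0$. The span $\mathcal V$ of $v_0$, $v_{1/2}$ and $v_1$ is three-dimensional and invariant under $H$, and $[\cdot,\cdot]$ vanishes on it. By \eqref{MH}, the form of $L_\omega$ vanishes on $\mathcal V$.

Suppose that $\ind L_\omega\le2$. Then some non-zero $u\in\mathcal V$ is orthogonal to the negative eigenspaces of $L_\omega$. From $(L_\omega u,u)=0$ we get $L_\omega u=0$, that is, $Hu=\omega u$. This is impossible, since the eigenvalues of $H$ on $\mathcal V$ are $0$, $1/2$ and $1$.
\end{proof}

Thus every $\omega\in(0,1/2)$ is a Floquet exponent at some $s<s_1$. The next proposition shows that only one such exponent is present at a time. The proof is a count of Krein signatures; see \cite{GLR} for this classical technique.

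\begin{proposition}\label{Pone}
Let $0<s<s_1$, $0<\omega<1/2$ and $\ker L_\omega\ne\{0\}$. Then {\rm(B)} holds, zero is a simple eigenvalue of $L_\omega$, and the derivative of this eigenvalue with respect to $\tau$ is not zero.
\end{proposition}

\begin{proof}
By \eqref{MH} and \eqref{low}, $H$ has compact resolvent. Let $R$ be the sum of the root subspaces of $H$ for its real eigenvalues in $(-1/2,1/2)$. Choose $\tau_0<1/2$ so that all these eigenvalues lie in $(-\tau_0,\tau_0)$.

The Riesz projection of a real eigenvalue is $[\cdot,\cdot]$-self-adjoint. Hence $[\cdot,\cdot]$ is non-degenerate on each of these root subspaces. Moreover, $R$ and the complementary invariant subspace $R'$ are orthogonal with respect to $[\cdot,\cdot]$ and to all the forms \eqref{MH}. Let $n_+$ and $n_-$ be the numbers of positive and negative squares of $[\cdot,\cdot]$ on $R$.

On $R$ the form of $M_\tau$ is non-degenerate for $|\tau|\ge\tau_0$. Letting $\tau\to\pm\infty$, we see that it has $n_-$ negative squares for $\tau\ge\tau_0$ and $n_+$ negative squares for $\tau\le-\tau_0$. On $R'$ this form is non-degenerate for $|\tau|\le\tau_0$, so its number of negative squares is constant on that interval. By \eqref{pencil},
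\[
n_+-n_-=\ind M_{-\tau_0}-\ind M_{\tau_0}\le1 .
\]
The form of $L_{1/2}$ is negative on an $n_-$-dimensional subspace of $R$. By \eqref{neutral} it vanishes on $v_1\in R'$. It is therefore non-positive on a subspace of dimension $n_-+1$, and \eqref{low} gives $n_-\le1$. We conclude that
\[
\dim R=n_++n_-\le3 .
\]

The root subspace of the eigenvalue $0$ is non-degenerate and contains $v_0$, with $[v_0,v_0]=0$. So its dimension is at least two. It follows that $0$ has algebraic multiplicity two, that $\omega$ is algebraically simple, and that $H$ has no other eigenvalue in $(-1/2,1/2)$. Now (B) follows from \eqref{low} and $L_\tau^{-1}=(\tau-H)^{-1}J^{-1}$.

Finally, let $v$ be a unit vector in $\ker L_\omega$. The derivative in question is $(Jv,v)=[v,v]$. It is not zero, because $v$ spans a root subspace.
\end{proof}

\section{Bifurcation analysis with small divisors}\label{Sbif}

In this section we prove Theorem \ref{Tbif}. The operators $L$ and $L_\tau$ refer to the wave $(\lambda_*,w_*)$.

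\subsection{Bifurcation equation}

For $k\in\Z^2$ put $e_k=e^{ik\cdot\varphi}$, $\kappa_k=k_1+\omega k_2$ and $|k|=|\kappa_k|+|k_2|$. By \eqref{dioph},
\begin{equation}\label{div}
|\kappa_k|^{-1}\le C|k|^\nu\qquad(k\ne0).
\end{equation}
For $u=\sum\hat u_ke_k$ with complex coefficients, define
\[
\|u\|_{\sigma,p}=\sum_k(1+|k|)^pe^{\sigma|k|}|\hat u_k|,\qquad \|u\|_\sigma=\|u\|_{\sigma,0}.
\]
Let $Y_\sigma$ and $X_\sigma$ be the spaces with the norms $\|u\|_\sigma$ and $\|(1+|D|)u\|_\sigma$. All these norms are submultiplicative, and
\begin{equation}\label{cauchy}
\|u\|_{\sigma-\rho,p}\le C_p\rho^{-p}\|u\|_\sigma\qquad(0<\rho\le\sigma\le1).
\end{equation}
The superscript $e$ marks the subspaces of even functions, $u(-\varphi)=u(\varphi)$. We use the bilinear pairing $\langle u,v\rangle=\sum\hat u_k\hat v_k$, denote transposes with respect to it by $\top$, and write $(f\otimes g)u=\langle g,u\rangle f$. Multiplication by an even function is symmetric, and $\langle e_ku,e_kv\rangle=\langle u,v\rangle$.

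Fix $\sigma_0\in(0,1/2)$ so that $w_*$ and $1/a$ belong to $X_{2\sigma_0}$. From now on, constants do not depend on $\sigma$ or $\rho$.

Consider first functions of $\varphi_1$ alone, with $|\tau|\le1$ and $0\le\sigma\le2\sigma_0$. Since $K$ is Lipschitz, $L_\tau-a(1+|D|)$ is bounded on $Y_\sigma$. Hence $L_\tau:X_\sigma\to Y_\sigma$ is Fredholm of index zero, as is $L_\tau:H^1\to L^2$. Equality of the indices and density of $Y_\sigma$ in $L^2$ imply that $u\in X_\sigma$ whenever $u\in H^1$ and $L_\tau u\in Y_\sigma$. Separating low and high modes, we also get
\begin{equation}\label{ell}
\|u\|_{X_\sigma}\le C\big(\|L_\tau u\|_\sigma+\|u\|_{L^2}\big).
\end{equation}
In particular $v\in X_{2\sigma_0}$. By (A) and the implicit function theorem, $w(\lambda)$ is holomorphic near $\lambda_*$ with values in $X_{2\sigma_0}$.

We seek $W=w(\lambda)+\eps U$ with $U$ even on $\T^2$. Then $\mathcal B(\lambda,W)=\eps\cG$, and the equation to be solved is
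\begin{equation}\label{G}
\cG(\lambda,U,\eps):=\partial_w\mathcal B(\lambda,w(\lambda))U-\eps\lambda\big(UKU+\tfrac12K(U^2)\big)=0 .
\end{equation}
It holds at the base point $(\lambda_*,U^0,0)$, where
\[
U^0=(\phi_++\phi_-)/\sqrt2,\qquad \phi_\pm=v(\pm\varphi_1)e^{\pm i\varphi_2}.
\]
The derivative $\cL=\partial_U\cG=\partial_w\mathcal B(\lambda,W)$ is symmetric. Introduce the odd functions
\[
V_1=c_*D_1W,\qquad V_2=D_2U,\qquad\text{where } c_*=\|w_*'\|_{L^2}^{-1}.
\]
Since $\mathcal B$ commutes with translations of $\T^2$,
\begin{equation}\label{E}
E_1:=\cL V_1=\eps c_*D_1\cG,\qquad E_2:=\cL V_2=D_2\cG .
\end{equation}
The values of $V_j$ at the base point are $V_1^0=c_*D_1w_*$ and $V_2^0=(\phi_+-\phi_-)/\sqrt2$. We measure the distance to the base point by
\[
\Delta_\sigma=|\lambda-\lambda_*|+|\eps|+\|U-U^0\|_{\sigma,\nu+1},\qquad 0<\sigma\le\sigma_0 .
\]
When $\Delta_\sigma$ is small, the functions $W$, $V_j$ and $\partial_\lambda\cG$ differ from their base values by $O(\Delta_\sigma)$ in the norm $\|\cdot\|_{\sigma,\nu}$.

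\subsection{Slow modulations of the phases}

Fix a small $\delta>0$ with $2\delta<\min(\omega,1-2\omega)$, and put
\[
\mathcal S=\{k\in\Z^2\setminus\{0\}:|\kappa_k|\le\delta\}.
\]
The second components of distinct elements of $\mathcal S\cup\{0\}$ differ by at least $3$. So the functions $e_kV_j^0$, $k\in\mathcal S$, $j=1,2$, are orthonormal. Let $c_{kj}(u)=\langle u,e_kV_j^0\rangle$. For a family of functions $F_{kj}$ define
\[
S[F]u=\sum_{k\in\mathcal S,\,j}c_{kj}(u)\,e_kF_{kj},\qquad\text{so that}\qquad
S[F]^\top u=\sum_{k\in\mathcal S,\,j}\langle u,e_kF_{kj}\rangle\,e_kV_j^0 .
\]
We write $F\prec f$ if $|\hat F_l|\le\hat f_l$ for all $l$. Young's inequality shows that
\begin{equation}\label{young}
\|S[F]u\|_{\sigma,p}+\|S[F]^\top u\|_{\sigma,p}\le C_p\|f\|_{\sigma,p}\|u\|_{\sigma,p}
\quad\text{if }F_{kj}\prec f\text{ for all }k,j .
\end{equation}
We shall use the operators
\[
\Pi=I-S[V_j^0],\qquad \Lambda=\Pi+S\big[V_j^0/|\kappa_k|\big],\qquad T=I+S[V_j-V_j^0],
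\]
\[
Q=T\Lambda=\Pi+S\big[V_j/|\kappa_k|\big].
\]
Thus $\Pi$ is the projection that removes the directions $e_kV_j^0$, and $Q$ sends $e_kV_j^0$ to $e_kV_j/|\kappa_k|$. The symmetric operators $\Pi$ and $\Lambda^{-1}$ are bounded on $X_\sigma$ and on $Y_\sigma$. By \eqref{div} and \eqref{young},
\begin{equation}\label{LT}
\|\Lambda u\|_\sigma\le C\|u\|_{\sigma,\nu},\qquad
\|(T-I)u\|_{\sigma,p}+\|(T^\top-I)u\|_{\sigma,p}\le C\Delta_\sigma\|u\|_{\sigma,p}
\end{equation}
for $p=0$ and $p=\nu$. Since the $V_j$ are odd and $\mathcal S=-\mathcal S$, all these operators preserve evenness.

\subsection{Lemmas}

The first lemma shows that $\Lambda$ absorbs all the small divisors at the base point. Put $g^0=\partial_\lambda\cG(\lambda_*,U^0,0)$.

\begin{lemma}\label{Lbase}
If $\delta$ is small enough, the map $(y,\ell)\mapsto\Lambda L\Lambda y+\ell g^0$ has a right inverse $Y_\sigma^e\to X_\sigma^e\times\C$ that is bounded uniformly in $\sigma\le\sigma_0$.
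\end{lemma}

\begin{proof}
Let $\tau_*\in\{0,\pm\omega\}$, and let $\phi$ be a unit vector in $\ker L_{\tau_*}$ with real Fourier coefficients. For small $t$, the compression $C_t$ of $L_{\tau_*+t}$ to $\phi^\perp$ is invertible. We extend $C_t^{-1}$ by $C_t^{-1}\phi=0$. By \eqref{ell}, it is uniformly bounded from $Y_\sigma$ to $X_\sigma$. The component $b_t$ of $L_{\tau_*+t}\phi$ in $\phi^\perp$ is $O(t)$, since $K$ is Lipschitz. Put
\begin{equation}\label{schur1}
d(t)=\langle L_{\tau_*+t}\phi,\phi\rangle-\langle C_t^{-1}b_t,b_t\rangle,\qquad \phi_t=\phi-C_t^{-1}b_t .
\end{equation}
Then $L_{\tau_*+t}$ is invertible if and only if $d(t)\ne0$, and in that case
\begin{equation}\label{schur2}
L_{\tau_*+t}^{-1}=d(t)^{-1}\phi_t\otimes\phi_t+C_t^{-1}.
\end{equation}
For $\tau_*=0$, condition (B) gives $|d(t)|\ge ct^2$. For $\tau_*=\pm\omega$, condition (C) gives $d(t)=\pm\mu_\tau t+O(t^2)$. We take $\delta$ so small that these formulae apply for $0<|t|\le\delta$.

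Call the span of the $e_k$ with $k_2=n$ the row $n$. Its elements can be written as $e_ku(\varphi_1)$ with $|\kappa_k|\le1$, and $L(e_ku)=e_kL_{\kappa_k}u$. The norms of $e_ku$ in $X_\sigma$ and $Y_\sigma$ are uniformly comparable to $e^{\sigma|n|}$ times those of $u$. For $k\in\mathcal S\cup\{0\}$, we group the rows $k_2-1,k_2,k_2+1$ into a cluster. The clusters are disjoint. The operator $\Lambda L\Lambda$ preserves each cluster and each remaining row, so we may treat them separately.

On a remaining row we have $\Lambda=I$, and $n\omega$ is at distance more than $\delta$ from $\{0,\pm\omega\}+\Z$. There the inverse is uniformly bounded, by (B) and \eqref{ell}.

Let $k\in\mathcal S$ and $t=\kappa_k$. After division by $e_k$, the operator $L$ acts on the cluster of $k$ as $L_{t-\omega}\oplus L_t\oplus L_{t+\omega}$. Note that
\[
\phi_+\otimes\phi_+-\phi_-\otimes\phi_-=U^0\otimes V_2^0+V_2^0\otimes U^0 .
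\]
Hence, by \eqref{schur2}, on this cluster
\[
L^{-1}=O(t^{-2})\,\big(V_1^0+O(t)\big)\otimes\big(V_1^0+O(t)\big)
+\frac{U^0\otimes V_2^0+V_2^0\otimes U^0}{\mu_\tau t}+O(1).
\]
Since $\Lambda^{-1}$ multiplies $V_1^0$ and $V_2^0$ by $|t|$, the operator $\Lambda^{-1}L^{-1}\Lambda^{-1}$ is bounded uniformly in $k$. The inverses constructed so far commute with the reflection $\varphi\mapsto-\varphi$.

On the cluster of $k=0$ we again have $\Lambda=I$. By (A), $L$ is invertible on the even functions of the row $0$.On the even functions of the rows $\pm1$, its kernel and cokernel are spanned by $U^0$. The function $g^0$ lies in these two rows, and $\langle g^0,U^0\rangle=\mu_\lambda\ne0$. This completes the proof.
\end{proof}

The next lemma shows that the same cancellation persists near the base point, up to an error proportional to the functions \eqref{E}.

\begin{lemma}\label{Lfact}
If $\Delta_\sigma$ is small, then $Q^\top\cL Q=\mathcal A+\mathcal R$, where $\mathcal A$ and $\mathcal R$ preserve evenness and
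\begin{align}
&\|(\mathcal A-\Lambda L\Lambda)y\|_\sigma\le C\Delta_\sigma\|y\|_{X_\sigma},\label{estA}\\
&\|\mathcal Ry\|_{\sigma-2\rho}\le C\rho^{-2\nu}\big(\|E_1\|_\sigma+\|E_2\|_\sigma\big)\|y\|_\sigma\qquad(0<2\rho<\sigma).\label{estR}
\end{align}
\end{lemma}

\begin{proof}
Put $K^t=K(D+t)-K(D)$. Then
\begin{equation}\label{comm}
\cL(e_kV_j)=e_k\big(E_j+B_j(\kappa_k)\big),\qquad
B_j(t)=K^tV_j-\lambda WK^tV_j-\lambda K^t(WV_j).
\end{equation}
Denote by $\underline u$ the function with the Fourier coefficients $|\hat u_l|$, and set $V=\underline{V_1}+\underline{V_2}$. The Lipschitz bound for $K$ gives
\begin{equation}\label{major}
B_j(t)\prec|t|f,\qquad f=(1+2|\lambda|\underline W)V .
\end{equation}
Since $\cL$ is symmetric,
\begin{equation}\label{blocks}
Q^\top\cL Q=\Pi\cL\Pi+\Pi S[F]+S[F]^\top\Pi+\mathcal M ,
\end{equation}
where $F_{kj}=(E_j+B_j(\kappa_k))/|\kappa_k|$ and
\[
\mathcal My=\sum_{k,l\in\mathcal S}\sum_{i,j}m_{li,kj}\,c_{kj}(y)\,e_lV_i^0,\qquad
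m_{li,kj}=\frac{\langle e_lV_i,\cL(e_kV_j)\rangle}{|\kappa_l||\kappa_k|}.
\]
In $m_{li,kj}$ we apply \eqref{comm} to $e_kV_j$ if $|\kappa_k|\le|\kappa_l|$. Otherwise we move $\cL$ to the other side and apply \eqref{comm} to $e_lV_i$. This rule is invariant under $(k,l)\mapsto(-k,-l)$.

Let $\mathcal R$ consist of all the terms in \eqref{blocks} that contain $E_1$ or $E_2$, and let $\mathcal A$ be the rest. Each term of $\mathcal R$ is a convolution combined with at most two divisions by $|\kappa_k|$ or $|\kappa_l|$. So \eqref{estR} follows from \eqref{div}, \eqref{cauchy} and Young's inequality.

We now show that $\mathcal A$ is bounded from $X_\sigma$ to $Y_\sigma$. This is clear for $\Pi\cL\Pi$. For the contributions of $S[F]$ and $S[F]^\top$ it follows from \eqref{major} and \eqref{young}. It remains to consider the part $m'_{li,kj}$ of $m_{li,kj}$ that contains $B_i$ or $B_j$.

Let $k\ne l$. We have $|\kappa_{l-k}|\le2\max(|\kappa_k|,|\kappa_l|)$. Therefore, by \eqref{major} and \eqref{div},
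\[
|m'_{li,kj}|\le\frac{\min(|\kappa_k|,|\kappa_l|)}{|\kappa_k||\kappa_l|}\,\widehat{(Vf)}_{l-k}
\le C|l-k|^\nu\,\widehat{(Vf)}_{l-k}.
\]
These entries define an operator of norm at most $C\|V\|_{\sigma,\nu}\|f\|_{\sigma,\nu}$ on $Y_\sigma$.

Let $k=l$ and $t=\kappa_k$. Then
\[
m'_{ki,kj}=t^{-2}\sum_{n\in\Z^2}\big(K(\kappa_n+t)-K(\kappa_n)\big)q_n,
\]
where
\[
q_n=\widehat{(V_i)}_n\widehat{(V_j)}_n-\lambda\widehat{(WV_i)}_n\widehat{(V_j)}_n-\lambda\widehat{(V_i)}_n\widehat{(WV_j)}_n .
\]
All the functions appearing in $q_n$ are odd, so $q_0=0$ and $q_{-n}=q_n$. Pairing $n$ with $-n$ turns the first difference of $K$ into a second difference, and
\[
|K(x+t)+K(x-t)-2K(x)|\le Ct^2/|x|\qquad(x\ne0).
\]
Indeed, for $|t|\ge|x|/2$ this follows from the Lipschitz bound. For $|t|<|x|/2$ it follows from the boundedness of $xK''(x)$ on $\R\setminus\{0\}$. Hence
\[
|m'_{ki,kj}|\le C\sum_n|n|^\nu|q_n|\le C\|V\|_{\sigma,\nu}\|f\|_{\sigma,\nu}.
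\]

We have written $\mathcal A$ as a finite sum of expressions that are multilinear in $\lambda,W,V_1,V_2$, with $W$ even and $V_j$ odd. Each is bounded by the product of the norms $\|\cdot\|_{\sigma,\nu}$ of its arguments. So $\mathcal A$ differs from its base value by $O(\Delta_\sigma)$. At the base point $E_j=0$ and $Q=\Lambda$, so this value is $\Lambda L\Lambda$. This proves \eqref{estA}.
\end{proof}

\begin{lemma}\label{Lstep}
There are positive constants $\delta_1$, $C$ and $m$ with the following property. Let $\sigma_0/2\le\sigma'<\sigma\le\sigma_0$, $\Delta_\sigma\le\delta_1$ and $r=\|\cG(\lambda,U,\eps)\|_\sigma$. Then there are $\ell\in\C$ and an even function $u$ such that
\begin{equation}\label{step1}
|\ell|+\|u\|_{\sigma',\nu+1}\le C(\sigma-\sigma')^{-m}r .
\end{equation}
If the right-hand side of \eqref{step1} is at most $\delta_1$, then
\begin{equation}\label{step2}
\|\cG(\lambda+\ell,U+u,\eps)\|_{\sigma'}\le C(\sigma-\sigma')^{-m}r^2 .
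\end{equation}
\end{lemma}

\begin{proof}
Put $\rho=(\sigma-\sigma')/3$. We have $Q^\top=\Lambda T^\top$ and $\Lambda g^0=g^0$. By \eqref{LT} and \eqref{cauchy},
\[
\|Q^\top\partial_\lambda\cG-g^0\|_\sigma\le C\Delta_\sigma,\qquad \|Q^\top\cG\|_{\sigma-\rho}\le C\rho^{-\nu}r .
\]
We apply Lemmas \ref{Lbase} and \ref{Lfact} with $\sigma-\rho$ in place of $\sigma$. If $\delta_1$ is small, a Neumann series gives a solution of
\[
\mathcal Ay+\ell\,Q^\top\partial_\lambda\cG=-Q^\top\cG,\qquad |\ell|+\|y\|_{X_{\sigma-\rho}}\le C\rho^{-\nu}r ,
\]
with $y$ even. Let $u=Qy=T\Lambda y$. Then $\|u\|_{\sigma-2\rho}\le C\rho^{-2\nu}r$, and \eqref{step1} follows from \eqref{cauchy}.

By construction, $Q^\top(\cG+\cL u+\ell\,\partial_\lambda\cG)=\mathcal Ry$. The operator $(T^\top)^{-1}\Lambda^{-1}$ is bounded on $Y_{\sigma'}$, and \eqref{E} gives $\|E_j\|_{\sigma-\rho}\le Cr/\rho$. So \eqref{estR} yields
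\[
\|\cG+\cL u+\ell\,\partial_\lambda\cG\|_{\sigma'}\le C\rho^{-3\nu-1}r^2 .
\]
Near the base point, the second derivatives of $\cG(\cdot,\cdot,\eps):\C\times X_{\sigma'}\to Y_{\sigma'}$ are bounded. Taylor's formula now gives \eqref{step2}, after $C$ and $m$ are increased.
\end{proof}

\subsection{Proof of Theorem \ref{Tbif}}

Let $\eps\in\C$ be small. We start from $(\lambda_*,U^0)$ and apply Lemma \ref{Lstep} repeatedly, with the widths $\sigma_n=\sigma_0(1+2^{-n})/2$. Let $r_n$ be the $Y_{\sigma_n}$-norm of $\cG$ at the $n$th approximation. By \eqref{G}, $r_0\le C|\eps|$.

As long as the lemma applies, $r_{n+1}\le C_12^{mn}r_n^2$, and the $n$th correction has size at most $C_12^{mn}r_n$. Thus the numbers $\theta_n=C_12^{m(n+1)}r_n$ satisfy $\theta_{n+1}\le\theta_n^2$. If $\theta_0\le1/2$, the corrections add up to at most $2\theta_0\le C|\eps|$. For small $\eps$, the hypotheses of the lemma therefore hold at every step, by induction.

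The approximations converge in $\C\times X_{\sigma_0/2}$ to a solution $(\lambda_\eps,U_\eps)$ of \eqref{G}, and
\[
|\lambda_\eps-\lambda_*|+\|U_\eps-U^0\|_{X_{\sigma_0/2}}\le C|\eps| .
\]
Each approximation is holomorphic in $\eps$ and the convergence is uniform, so the limit is holomorphic. For real $\eps$, every step keeps $\lambda$ and the Fourier coefficients of $U$ real. Being even, $U_\eps$ is then real-valued. The function $W_\eps=w(\lambda_\eps)+\eps U_\eps$ satisfies \eqref{bab} and \eqref{expansion}. \qed

\section{Quasi-periodic bifurcations on the branch of Stokes waves}

\subsection{Proof of Theorem \ref{Tspec}}

\emph{1. Infinite depth.} Let $\mathcal O$ be the set of $s\in(0,s_1)$ for which $L_\tau$ has a kernel at some $\tau\in(0,1/2)$. By Proposition \ref{Pone}, this value $\tau=\tau(s)$ is unique, and it is a simple zero of a simple eigenvalue. By the implicit function theorem, $\mathcal O$ is open and $\tau(s)$ is analytic in the local parameters of Theorem \ref{Tbranch}(i).

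Let $I\subset(0,1/2)$ be a compact interval. By Proposition \ref{Pcross} and continuity, there is $s'<s_1$ at which $\ind L_\omega\ge3$ for all $\omega\in I$. At $s=0$ these operators are invertible and have two negative eigenvalues. Hence the set
\[
\mathcal O_I=\{s\in[0,s']:\ker L_\omega\ne\{0\}\text{ for some }\omega\in I\}
\]
is a compact subset of $\mathcal O$, and $\tau(\mathcal O_I)=I$.

We cover $\mathcal O_I$ by finitely many compact intervals, each contained in an analytic chart. On each of them $\tau$ has finitely many critical values. By Theorem \ref{Tbranch}(ii), $L_0$ has an even kernel at only finitely many points of $\mathcal O_I$. So, with finitely many exceptions, every $\omega\in I$ equals $\tau(s)$ at a point where $\tau$ has non-zero derivative and $L_0$ has no even kernel.

We check (A)--(C) at such a point. Every element of $\ker L_0$ is odd. For odd $u$ we have $(P_-u)(\xi)=-(P_+u)(-\xi)$, so $[u,u]=0$ because $a$ is even. By \eqref{MH} and \eqref{neutral}, the form of $L_{1/2}$ vanishes on $\ker L_0\oplus\C v_1$. Then \eqref{low} gives $\dim\ker L_0=1$, which is (A). Proposition \ref{Pone} gives (B), the simplicity in (C), and $\mu_\tau\ne0$. Differentiating $\mu(\tau(s),\lambda_s)=0$ with respect to the local parameter, we obtain $\mu_\lambda\ne0$.

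Let $\mathcal E$ be the set of $\omega\in(0,1/2)$ for which no wave on the branch satisfies (A)--(C). We have shown that $\mathcal E\cap I$ is finite for every $I$.

\smallskip
\emph{2. Large depth.} Fix $\omega\notin\mathcal E$ and a deep-water wave $(\lambda_*,w_*)$ satisfying (A)--(C). We have
\[
0\le t\coth(ht)-|t|\le1/h .
\]
Moreover, as $h\to\infty$, this difference tends to zero with all its derivatives, uniformly on $|t|\ge c$ for each $c>0$. For large $h$ and $\lambda$ near $\lambda_*$, the implicit function theorem in the space of even functions of $\varphi_1$ in $X_{2\sigma_0}$ gives regular waves $w_h(\lambda)$. They converge to $w(\lambda)$, together with their $\lambda$-derivatives. The corresponding operators $L_\tau:H^1\to L^2$ converge in norm, uniformly in $\tau\in[0,1/2]$.

Near $(\omega,\lambda_*)$ the simple eigenvalue $\mu_h(\tau,\lambda)$ converges to $\mu(\tau,\lambda)$ in $C^1$. So there are $\lambda^h\to\lambda_*$ with $\mu_h(\omega,\lambda^h)=0$. Consider the wave $w=w_h(\lambda^h)$ for large $h$. It satisfies (C), and $\omega$ is the only zero of $\mu_h(\cdot,\lambda^h)$ in a fixed neighbourhood. The kernel of $L_0$ is at most one-dimensional and contains $w'$, so (A) holds. For any fixed $t_1>0$ and large $h$, norm convergence shows that $L_\tau$ is invertible for $\tau\in[t_1,1/2]\setminus\{\omega\}$.

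It remains to verify (B) near $\tau=0$. We use \eqref{schur1} with $\tau_*=0$ and $\phi=Dw/\|w'\|_{L^2}$. For $|t|\le t_1$, with $t_1$ small and fixed, the operators $C_t^{-1}$ converge uniformly as $h\to\infty$. Both $\phi$ and $w\phi$ have mean zero, so $L_t\phi$ depends on $t$ only through the values $K(j+t)$ with $j\in\Z\setminus\{0\}$. Therefore $t\mapsto L_t\phi$ converges in $C^2$. This function vanishes at $t=0$, and $\langle L_t\phi,\phi\rangle$ is even in $t$. It follows that $b_t/t$ and $\langle L_t\phi,\phi\rangle/t^2$ converge uniformly on $0<|t|\le t_1$, and so does $d(t)/t^2$. The limit of the last function is bounded away from zero, by (B) for $h=\infty$. Now \eqref{schur2} gives (B) for large $h$. \qed

\subsection{Proofs of Theorem \ref{Tmain} and Corollary \ref{Cmain}}\label{Sfinal}

Let $\omega$ and $h$ be as in Theorem \ref{Tmain}. Theorems \ref{Tspec} and \ref{Tbif} give the solutions \eqref{expansion}, which satisfy \eqref{reg} for small $\eps$. Lemma \ref{Lconf} turns them into solutions of \eqref{ww}. The formulae for $\alpha$ and $N$ in its proof depend analytically on $\eps$.

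By \eqref{expansion}, for small $\eps\ne0$ the frequencies of $W_\eps(\xi,\omega\xi)$ include a non-zero integer and a number from $\omega+\Z$. Their ratio is irrational, so this function is not periodic. By Lemma \ref{Lconf}, neither is $\eta_\eps$. This proves Theorem \ref{Tmain}.

Now let $k_2/k_1$ be Diophantine. Its orbit under the fractional linear action of $GL_2(\Z)$ is dense in $\R$ and consists of Diophantine numbers. So it contains some $\omega\in(0,1/2)\setminus\mathcal E$, and
\[
\Z+\omega\Z=c\,(k_1\Z+k_2\Z)\qquad\text{for some }c>0 .
\]
After a linear automorphism of $\T^2$, a deep-water profile $\eta_\eps$ from Theorem \ref{Tmain} takes the form $N(ck_1X,ck_2X)$. Rescaling lengths makes $c=1$, and rescaling velocities gives the prescribed gravity. This proves Corollary \ref{Cmain}. \qed

\end{document}
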